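\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.1cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rey}{\mathcal{R}}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{On the growth of steady Navier-Stokes flows with the Reynolds number:\\ polynomial bounds under arbitrary inflow and outflow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the steady Navier-Stokes equations in a bounded planar Lipschitz domain, with a prescribed boundary velocity whose fluxes through the single boundary components are arbitrary. We prove that the Dirichlet norm of every weak solution is bounded by a power of the Reynolds number. The classical Leray-Hopf bound is exponential and requires these fluxes to be zero or small, while for large fluxes the a priori estimate of Korobkov, Pileckas and Russo is obtained by contradiction and carries no rate. Our main tool is a solenoidal extension that is cut off along the streamlines of the solution itself. As an application, the volume integral formula for the fluid forces yields polynomial bounds on the drag and lift of any planar obstacle, and on the drag of a body of revolution in axisymmetric flow, uniformly in the size of the container.
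\end{abstract}

\section{Introduction}

When a viscous fluid is pushed through a container or past a body, one would like to know how much power the motion can absorb as the viscosity decreases. Dimensional analysis suggests that this power stays bounded. The rigorous estimates available for general inflow and outflow are very far from that prediction, even for steady planar motions.

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. We write
$$
\R^2\setminus\Omega=K_0\cup K_1\cup\dots\cup K_N ,
$$
where the $K_j$ are the connected components of the complement and $K_0$ is the unbounded one. We study the system
\begin{equation}\label{ns}
\left\{
\begin{aligned}
&-\eta\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \nabla\cdot u=0\ \ \text{ in }\ \Omega,\\
&u=h\ \ \text{ on }\ \partial\Omega,
\end{aligned}
\right.
\end{equation}
for the velocity $u$ and the pressure $p$. Here $\eta>0$ is the viscosity, $f$ is an external force, and the fluxes $\mathcal F_j=\int_{\partial K_j}h\cdot n$ are only subject to the necessary condition
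\begin{equation}\label{flux}
\mathcal F_0+\dots+\mathcal F_N=0 .
\end{equation}
If $U$ measures the size of the data, $\Rey=U/\eta$ is the Reynolds number.

When all the $\mathcal F_j$ vanish, the method of Leray \cite{leray} and Hopf \cite{hopf}, see also \cite[Chapter IX]{galdi}, bounds $u$ through a solenoidal extension of $h$ concentrated near $\partial\Omega$. If fluid crosses the boundary, this extension varies on a length of order $e^{-C\Rey}$, and the outcome is
\begin{equation}\label{hopfbound}
\|\nabla u\|_{L^2(\Omega)}\le C\,U e^{C\Rey}.
\end{equation}
Polynomial bounds are known for tangential data, see Doering \& Constantin \cite{dc} and Miranville \& Wang \cite{mw}. For large fluxes a Leray-Hopf extension need not exist \cite{takeshita}, and the solvability of \eqref{ns}--\eqref{flux} (Leray's problem) was established only in 2015, by Korobkov, Pileckas \& Russo \cite{kpr}. See \cite{gkrs} for junctions of channels, and Zhang \cite{zhang} for Lipschitz domains and data of low regularity. The estimate in \cite{kpr} comes from a compactness argument, so it does not say how the solutions depend on $\Rey$. A similar gap concerns the drag. Kumar \& Garaud \cite{kg} bounded the drag coefficient of a flat plate parallel to the stream, and Vasseur \& Yang \cite{vy} bounded the limiting skin friction of a general body, but these results do not control the form drag of a body that displaces fluid. To the best of our knowledge, it has remained open whether \eqref{hopfbound} can be replaced by a power of $\Rey$, and whether any rate holds for large fluxes.

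The main goal of this article is to answer both questions. In Theorem \ref{main} we prove that, under the sole condition \eqref{flux}, \emph{every} weak solution of \eqref{ns} satisfies
\begin{equation}\label{poly}
\|\nabla u\|_{L^2(\Omega)}\le C\,U\Rey^{\kappa},
\end{equation}
with $C$ and $\kappa$ depending only on $\Omega$. For regular data with zero fluxes one can take $\kappa=3$ (Theorem \ref{zero}). As an application, Theorem \ref{drag} bounds the drag and lift of a planar obstacle by $CU^2\Rey^5$, and the drag of a sphere, or any body of revolution, in axisymmetric flow by $CU^2\Rey^{13/2}$. We do not claim that these exponents are optimal, and we do not treat unsteady or general three-dimensional flows.

Our starting point is the work of Sperone \cite{sperone}, see also \cite{fgs}. There, velocity and forces are estimated for small inflows by testing the equations with a solenoidal extension of controlled norm; for the forces, this is the curl of a truncated potential. We keep this scheme, but we let the truncation depend on the \emph{stream function of the solution}. Such a cut-off is transported by the flow, so its derivatives drop out of the convective term. For nonzero fluxes we combine this device with a quantitative form of the Prandtl-Batchelor principle \cite{batchelor}, namely that the vorticity is almost constant on closed streamlines. The idea of studying the streamlines that separate boundary components, near the maximum of the Bernoulli pressure, is borrowed from \cite{kpr}. Unlike \cite{kpr}, we never pass to the Euler limit. A truncated stream function also serves as a test function, for a different purpose, in \cite{sz}.

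Section \ref{tools} collects the analytic tools. The a priori bounds for \eqref{ns} are proved in Section \ref{bvp}, and Section \ref{forces} deals with the forces.

\section{Tools from real and complex analysis}\label{tools}

We write $\nabla^\perp=(-\partial_2,\partial_1)$, and $\|\cdot\|_p$ for the $L^p$-norm over the set where a function is defined. The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the viscosity or on the solution.

\subsection{Solenoidal extensions adapted to a stream function}

\begin{proposition}\label{thin}
Let $\phi\in H^1_{\rm loc}(\R^d)$, and let $Z\in L^2(\R^d)$ be a compactly supported vector field with $\nabla\cdot Z\in L^1(\R^d)$. For every Borel set $E\subset\R$ of finite measure,
$$
\left|\int_{\{\phi\in E\}}Z\cdot\nabla\phi\right|\le |E|\,\|\nabla\cdot Z\|_1 .
$$
\end{proposition}
\begin{proof}
The function $T(s)=|E\cap(-\infty,s)|$ is Lipschitz, with $0\le T\le|E|$ and $\nabla T(\phi)=\mathbf 1_E(\phi)\nabla\phi$ almost everywhere. The integral therefore equals $-\int T(\phi)\,\nabla\cdot Z$.
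\end{proof}

Given $c_0,\dots,c_N\in\R$, we set $\varrho(s)=\min_j|s-c_j|$. For $t\ge1$, by mollifying the characteristic function of $\{\varrho<2t\}$ we obtain $g\in C^\infty(\R;[0,1])$ such that
\begin{equation}\label{g}
g=1\ \text{ on }\{\varrho\le t\},\qquad |\operatorname{supp}g|\le6(N+1)t,\qquad |g'|\le C/t,\qquad|g''|\le C/t^2 .
\end{equation}

\begin{proposition}\label{ext}
Let $B'\Subset B$ be two discs, let $\Psi\in W^{2,\infty}(\R^2)$ be supported in $B'$, and let $\phi\in H^2(B)$. Put $X=1+\|\nabla\phi\|_{H^1(B)}$. For $\Lambda\ge1$, take $g$ as in \eqref{g} with $t=\Lambda X^{1/3}$. Then $\Theta=\Psi\,g(\phi)$ belongs to $H^2(\R^2)$, and
$$
\|\Delta\Theta\|_2\le C\left(1+\frac X\Lambda\right),\qquad \|\nabla^\perp\phi\cdot\nabla\Theta\|_2\le C\Lambda^{1/2}X^{2/3},
$$
where $C$ depends only on $B$, $B'$, $N$ and an upper bound for $\|\Psi\|_{W^{2,\infty}}$.
\end{proposition}
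\begin{proof}
Let $E=\operatorname{supp}g$, and let $\xi\in C_c^\infty(B;[0,1])$ equal $1$ on $B'$. Proposition \ref{thin}, with $Z=\xi\nabla\phi$ and with $Z=\xi|\nabla\phi|^2\nabla\phi$, and the embedding $H^1\subset L^4$ give
$$
\int_{B'\cap\{\phi\in E\}}|\nabla\phi|^2\le CtX,\qquad \int_{B'\cap\{\phi\in E\}}|\nabla\phi|^4\le CtX^3 .
$$
Since $\nabla^\perp\phi\cdot\nabla\Theta=g(\phi)\nabla^\perp\phi\cdot\nabla\Psi$, the second assertion follows. For the first one we expand
$$
\Delta\Theta=g(\phi)\Delta\Psi+g'(\phi)\,(2\nabla\phi\cdot\nabla\Psi+\Psi\Delta\phi)+g''(\phi)\Psi|\nabla\phi|^2 ,
$$
so that $\|\Delta\Theta\|_2\le C(1+X/t+X^{3/2}t^{-3/2})\le C(1+X/\Lambda)$.
\end{proof}

\subsection{A unique continuation estimate between closed level curves}

A Jordan curve in $\Omega$ is called \emph{essential} if each component of its complement in $\R^2$ contains at least one of the sets $K_j$. The length of an essential curve is at least $c=c(\Omega)$. We consider functions $\psi$ such that
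\begin{equation}\label{psi}
\psi\in H^2(\R^2),\qquad \psi\equiv c_j\ \text{ on }K_j,\qquad c_0=0,\qquad \|\Delta\psi\|_2=1 .
\end{equation}
They have support in a fixed disc, so $\|\psi\|_{H^2}+\|\psi\|_{C^{1/2}}\le C$. The point of the next result is that its constants do not depend on the shape of the curves.

\begin{proposition}\label{ucp}
There are $C>0$ and $\alpha\in(0,1]$, depending only on $\Omega$, with the following property. Let $D\subset\R^2$ be a domain whose boundary consists of $m\ge1$ disjoint essential curves $S_1,\dots,S_m$ of class $C^2$. Let $\psi$ satisfy \eqref{psi} and $\psi\equiv s_i$ on $S_i$. If $K_j\subset D$, then
$$
\min_i|s_i-c_j|\le C\,\|\Delta\psi\|_{L^2(D)}^{\alpha}.
$$
\end{proposition}
\begin{proof}
Fix once and for all a closed disc $B_l\subset K_l$, with center $z_l$, for each $l$. Every component of $\R^2\setminus D$ contains some $K_l$ with $l\ne j$, hence $m\le N$. We regard $D$ as a domain of the Riemann sphere, adding $\infty$ if $K_0\subset D$. Let $G(z,w)$ be its Green function, with singularity $-\log|z-w|$. Comparison with the Green function of the exterior of a disc $B_l\subset\R^2\setminus D$ gives
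\begin{equation}\label{green}
G(z,w)\le C+\log^+\frac1{|z-w|}\qquad\forall z\in D,\ \ \forall w\in D\cap(\overline\Omega\cup B_j).
\end{equation}
Put $e=\|\Delta\psi\|_{L^2(D)}\le1$. By \eqref{green}, the Green potential of $\Delta\psi$ is bounded by $Ce$. Subtracting it from $\psi-c_j$, we obtain a harmonic function $H$ in $D$ such that
$$
|H|\le C\ \text{ in }D,\qquad H=s_i-c_j\ \text{ on }S_i,\qquad |H|\le Ce\ \text{ on }B_j .
$$

Let $G_j=G(\cdot,z_j)$. By \eqref{green}, $\{G_j>x_0\}\subset B_j$ for some $x_0=x_0(\Omega)$. It is classical that the Green function of an $m$-connected domain has $m-1$ critical points, counted with multiplicity, see \cite{nevanlinna}. Consider the lines of steepest descent of $G_j$ issuing from $z_j$, labelled by their initial angle. A critical point of multiplicity $k$ receives at most $k+1\le2k$ of them. Hence all these lines, with at most $2(m-1)$ exceptions, reach $\partial D$, and some interval of angles of length $\pi/N$ contains no exception. On the union of the corresponding lines, $G_j$ and a conjugate function define a conformal map onto the half-strip $\{x>0,\ |y|<\pi/(2N)\}$. By connectedness, these lines all end on the same curve $S_i$.

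In the coordinates $(x,y)$, the function $H$ is harmonic and bounded by $C$, it equals $s_i-c_j$ for $x=0$, and $|H|\le Ce$ for $x>x_0$. Odd reflection of $H-(s_i-c_j)$ extends $H$ harmonically to the whole strip, with a bound of the same form. We apply the three circles inequality for harmonic functions along a chain of discs joining $(x_0+2,0)$ to the origin. The chain depends only on $x_0$ and $N$, so $|s_i-c_j|=|H(0,0)|\le Ce^\alpha$.
\end{proof}

\section{The Navier-Stokes boundary-value problem}\label{bvp}

Throughout this section, constants depend only on $\Omega$.

\begin{definition}
Given $h\in H^{1/2}(\partial\Omega)$ and $f\in L^2(\Omega)$, a solenoidal field $u\in H^1(\Omega)$ with trace $h$ is a \textbf{weak solution} of \eqref{ns} if
$$
\eta\int_\Omega\nabla u\cdot\nabla\varphi+\int_\Omega(u\cdot\nabla)u\cdot\varphi=\int_\Omega f\cdot\varphi
$$
for every solenoidal $\varphi\in H^1_0(\Omega)$.
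\end{definition}

The choice $\varphi=\nabla^\perp\theta$ shows that
\begin{equation}\label{weak}
\int_\Omega(\curl u)\,(\eta\Delta\theta+u\cdot\nabla\theta)=\int_\Omega f\cdot\nabla^\perp\theta
\end{equation}
for every $\theta\in H^2_{\rm loc}(\R^2)$ that is constant on each $K_j$. Notice also that $u/U$ solves \eqref{ns} with viscosity $\eta/U$ and data $h/U$, $f/U^2$. We may therefore always assume that $U=1$ and $\Rey=1/\eta$.

\subsection{Boundary data with zero fluxes}

\begin{theorem}\label{zero}
Let $f=0$, and let $h$ be the trace of $\nabla^\perp\Psi$ for some $\Psi\in W^{2,\infty}(\R^2)$. Put $U=\eta+\|\Psi\|_{W^{2,\infty}}$ and $\Rey=U/\eta$. Every weak solution of \eqref{ns} satisfies $\|\nabla u\|_2\le CU\Rey^3$.
\end{theorem}
\begin{proof}
Let $U=1$. After multiplication by a fixed cut-off equal to $1$ near $\overline\Omega$, we may assume that $\Psi$ is supported in a fixed disc and that $|\Psi|\le1$. Extending $u-\nabla^\perp\Psi$ by zero, we find $\phi\in H^2(\R^2)$ with $u=\nabla^\perp\phi$ in $\Omega$ and $\phi=\Psi+c_j$ on $K_j$, where $c_0=0$. Put $W=\|\curl u\|_{L^2(\Omega)}$, and take $X$ and $\Theta$ as in Proposition \ref{ext}, with $B\supset\overline\Omega$. Since $\phi$ has compact support, $X\le C(1+W)$.

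On $K_j$ we have $|\phi-c_j|\le1\le t$, hence $\Theta=\Psi$ there. Thus $\nabla^\perp\Theta$ is a solenoidal extension of $h$, and $\theta=\phi-\Theta$ is admissible in \eqref{weak}. As $u\cdot\nabla\phi=0$, we obtain
$$
\eta W^2=\int_\Omega(\curl u)(\eta\Delta\Theta+u\cdot\nabla\Theta)\le CW\left(\eta+\frac{\eta(1+W)}\Lambda+\Lambda^{1/2}(1+W)^{2/3}\right).
$$
Fixing $\Lambda=\Lambda(\Omega)$ large, we deduce that $\eta W\le C(1+W)^{2/3}$. Therefore $X\le C\eta^{-3}$.
\end{proof}

\subsection{Estimates along closed streamlines}

In this subsection $u$ is a weak solution with
\begin{equation}\label{norm}
\eta\le1,\qquad\|h\|_{H^{1/2}(\partial\Omega)}\le1,\qquad\|f\|_{H^1(\Omega)}\le1 .
\end{equation}
Let $b$ be the solution of the unforced Stokes problem with boundary value $h$. Then $\|b\|_{H^1}\le C$, and $|\nabla^kb|\le C_k\operatorname{dist}(\cdot,\partial\Omega)^{-k-1}$ by interior estimates. We assume that $J=\|\nabla(u-b)\|_2\ge1$ and write
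$$
u=b+Jv,\qquad v=\nabla^\perp\psi,\qquad\omega=J^{-1}\curl u ,
$$
where $v$ is extended by zero and $\psi$ satisfies \eqref{psi}. Then
\begin{equation}\label{close}
\|\omega-\Delta\psi\|_{L^2(\Omega)}\le C/J .
\end{equation}
By interior regularity, $\omega\in H^2_{\rm loc}(\Omega)$ and $\psi\in H^4_{\rm loc}(\Omega)\subset C^2(\Omega)$, and
\begin{equation}\label{vort}
-\eta\Delta\omega+(Jv+b)\cdot\nabla\omega=J^{-1}\curl f\quad\text{ in }\Omega .
\end{equation}
Moreover, \eqref{weak} and mollification give
\begin{equation}\label{weak2}
-\eta\int_\Omega\nabla\omega\cdot\nabla\theta+\int_\Omega\omega\,u\cdot\nabla\theta=J^{-1}\int_\Omega f\cdot\nabla^\perp\theta
\end{equation}
for every $\theta\in H^1_{\rm loc}(\R^2)$ whose gradient has compact support in $\Omega$. For $\delta\in(0,1)$ we set $\Omega_\delta=\{\varrho(\psi)>\delta\}\Subset\Omega$, where $\varrho$ is built from the constants $c_j$ in \eqref{psi}.

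\begin{proposition}\label{pb}
There is an absolute constant $a>0$ such that
$$
\int_{\Omega_\delta}|v\cdot\nabla\omega|\le C(\eta\delta)^{-a}J^{-1/3}.
$$
\end{proposition}
\begin{proof}
We denote by $M$ any quantity of the form $C(\eta\delta)^{-a}$ with $a$ absolute. Since $\|\psi\|_{C^{1/2}}\le C$, the set $\Omega_{\delta/8}$ lies at distance at least $c\delta^2$ from $\partial\Omega$. Hence $|b|+|\nabla b|+|\nabla^2b|\le M$ there. For the same reason, discs of radius $c\delta^2$ centered in $\Omega_{\delta/2}$ lie in $\Omega_{\delta/4}$.

Let $\chi$ be a smooth function of $\psi$, with values in $[0,1]$, equal to $1$ in $\Omega_{\delta/4}$ and to $0$ outside $\Omega_{\delta/8}$, and with $|\nabla\chi|\le C|\nabla\psi|/\delta$. We multiply \eqref{vort} by $\chi^4\omega$. The term containing $Jv$ vanishes, because $v\cdot\nabla\chi=0$. Setting $Y=\|\chi^2\nabla\omega\|_2$ and using $\|\omega\|_2+\|\nabla\psi\|_8\le C$, we get
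$$
Y^2\le M+M\int_\Omega\chi^2\omega^2(1+|\nabla\psi|^2)\le M+M\|\chi^2\omega\|_4\le M+M\|\nabla(\chi^2\omega)\|_{4/3}\le M+MY .
$$
Thus $Y\le M$, and so $\|\Delta\psi\|_{H^1(\Omega_{\delta/4})}\le M$. We cover $\Omega_{\delta/2}$ by at most $C\delta^{-4}$ discs of radius comparable to $\delta^2$. Interior estimates for the Laplacian then yield
\begin{equation}\label{local}
\|v\|_{L^\infty(\Omega_{\delta/2})}+\|\nabla v\|_{L^4(\Omega_{\delta/2})}+\|\omega\|_{L^4(\Omega_{\delta/2})}+\|\nabla\omega\|_{L^2(\Omega_{\delta/2})}\le M .
\end{equation}

Now let $\chi$ be a similar function of $\psi$, equal to $1$ in $\Omega_\delta$ and to $0$ outside $\Omega_{\delta/2}$, and put $w=\chi\omega$. By \eqref{vort} and \eqref{local}, $\|\nabla w\|_2\le M$ and
$$
\|Jv\cdot\nabla w-\eta\Delta w\|_2=\big\|\chi(J^{-1}\curl f-b\cdot\nabla\omega)-2\eta\nabla\chi\cdot\nabla\omega-\eta\,\omega\Delta\chi\big\|_2\le M .
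$$
We expand the square and use the identity $\int\Delta w\,(v\cdot\nabla w)=-\int\partial_iw\,\partial_iv_k\,\partial_kw$, together with the inequality $\|\nabla w\|_{8/3}\le C\|\nabla w\|_2^{3/4}\|\Delta w\|_2^{1/4}$. This gives
$$
J^2\|v\cdot\nabla w\|_2^2+\eta^2\|\Delta w\|_2^2\le M+MJ\|\nabla w\|_{8/3}^2\le M+MJ\|\Delta w\|_2^{1/2}\le\eta^2\|\Delta w\|_2^2+MJ^{4/3}.
$$
Hence $\|v\cdot\nabla w\|_2\le MJ^{-1/3}$, and $w=\omega$ in $\Omega_\delta$.
\end{proof}

In the rest of this subsection we fix $\delta\in(0,1)$ and assume that
\begin{equation}\label{H}
J\ge C_0(\eta\delta)^{-3a-6},
\end{equation}
with $C_0=C_0(\Omega)$ large. Then $\int_{\Omega_\delta}|v\cdot\nabla\omega|\le\delta^2$, and each of the finitely many quantities of the form $C/(\eta J)$ appearing below is smaller than $\delta$.

We say that $s\in\R$ is a \emph{good level} if $\varrho(s)>\delta$, $s$ is a regular value of $\psi$, and
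$$
\int_{\{\psi=s\}}\frac{|v\cdot\nabla\omega|}{|v|}\le\delta .
$$
Let $E$ be the set of the remaining levels. Sard's theorem, the coarea formula and Chebyshev's inequality give $|E|\le C\delta$. Proposition \ref{thin} with $Z=\nabla\psi$ then yields $\int_{\{\psi\in E\}}|\nabla\psi|^2\le C\delta$. Interpolating with $\|\nabla\psi\|_4\le C$, we obtain
\begin{equation}\label{bad}
\int_{\Omega\cap\{\psi\in E\}}|\omega|\,|b|\,|\nabla\psi|\le\|\omega\|_2\,\|b\|_8\,\|\nabla\psi\|_{L^{8/3}(\{\psi\in E\})}\le C\delta^{1/4}.
\end{equation}

By a \emph{streamline} we mean a connected component $S$ of $\{\psi=s\}$, for a good level $s$. It is a Jordan curve of class $C^2$ in $\Omega$. Let $\omega_S$ be the mean value of $\omega$ on $S$, and let $\gamma_S=\int_S|\nabla\psi|$. The definition of good level and the divergence theorem give
$$
|\omega-\omega_S|\le\delta\ \text{ on }S,\qquad\gamma_S\le\|\Delta\psi\|_1\le C .
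$$
The components of the regular level sets form countably many continuous families parametrized by $s$. For a Borel family $\mathcal A$ of streamlines we may thus define the non-atomic measures
$$
\mu(\mathcal A)=\int_\R\#\{S\in\mathcal A:\ \psi|_S=s\}\,ds,\qquad V(\mathcal A)=\int_{\mathcal A}|\omega_S|\,d\mu .
$$
Heuristically, $V$ is the variation of the Bernoulli pressure across the streamlines. If $\mathcal A$ consists of essential streamlines, then
\begin{equation}\label{V}
V(\mathcal A)\le C\min\Big\{\sup_{\mathcal A}|\omega_S|,\ \sup_{\mathcal A}\gamma_S\Big\},\qquad
\mu\big(\{S\in\mathcal A:\ \varrho(\psi|_S)<t\}\big)\le Ct^{1/2}\quad\forall t>0 .
\end{equation}
Indeed, these curves have length at least $c$, so the coarea formula gives $\mu(\mathcal A)\le C\int_{\bigcup\mathcal A}|\nabla\psi|$. This proves that $\mu(\mathcal A)\le C$ and, by Proposition \ref{thin} and the Schwarz inequality, also the last bound in \eqref{V}. Furthermore, $c^2\le\gamma_S\int_S|\nabla\psi|^{-1}$, whence $V(\mathcal A)\le C\sup_{\mathcal A}\gamma_S\int_\Omega(|\omega|+\delta)$.

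We call a streamline \emph{active} if it is essential, $|\omega_S|\ge2\delta$ and $\gamma_S\ge\delta$. By \eqref{V}, the essential streamlines that are not active have $V$-measure at most $C\delta$. An active streamline is oriented by the unit normal $n_S$ for which
$$
\omega_S\,(n_S\cdot\nabla\psi)<0 .
$$
We denote by $D_S$ the component of $\R^2\setminus S$ whose outward normal is $n_S$, and we put
$$
I(S)=\{j:\ K_j\subset D_S\},\qquad\mathcal F_S=\int_Su\cdot n_S .
$$
The \emph{type} $I(S)$ is a nonempty proper subset of $\{0,\dots,N\}$. If two distinct active streamlines $S$, $S'$ have the same type, then one of $D_S$, $D_{S'}$ contains the other. We write $S<S'$ when $D_S\subset D_{S'}$.

\begin{proposition}\label{order}
Let $S$ and $S'$ be distinct active streamlines.
\begin{itemize}
\item[(i)] If they have the same type and $S<S'$, then $\gamma_{S'}\le\gamma_S+\delta$. If in addition $\mathcal F_S\le0$, then $|\omega_{S'}|\le|\omega_S|+3\delta$.
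\item[(ii)] If they have complementary types, then $S'\not\subset D_S$.
\end{itemize}
\end{proposition}
\begin{proof}
In both cases $S$ and $S'$ bound an annular region $A\Subset\Omega$. Let $\mathcal F$ be the flux of $u$ that enters $A$ through $S$, and hence leaves it through $S'$. We claim that, for $s_1<s_2$,
\begin{equation}\label{claim}
\omega\le s_1\ \text{ on }S,\quad\omega\ge s_2\ \text{ on }S',\quad\mathcal F\,(s_1+s_2)\le0\qquad\Longrightarrow\qquad s_2-s_1<\delta .
\end{equation}
To see this, put $\theta=\min\{s_2,\max\{s_1,\omega\}\}$ in $A$, and extend it by the constants $s_1$ beyond $S$ and $s_2$ beyond $S'$. Since $\omega\nabla\theta=\nabla(\theta^2/2)$, identity \eqref{weak2} gives
$$
\eta\|\nabla\theta\|_2^2=\frac{\mathcal F}2(s_2^2-s_1^2)-J^{-1}\int_\Omega f\cdot\nabla^\perp\theta\le J^{-1}\|\nabla\theta\|_2 .
$$
The curves are essential, so $\theta$ equals $s_1$ on some $K_j$ and $s_2$ on another one. The Poincar\'e inequality in a fixed large disc yields $s_2-s_1\le C\|\nabla\theta\|_2\le C/(\eta J)<\delta$. This proves \eqref{claim}, and the same argument applies to $-\omega$.

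Taking $s_2=-s_1=\delta$ in \eqref{claim}, for $\omega$ and for $-\omega$, we see that $\omega_S$ and $\omega_{S'}$ have the same sign. Suppose that they are positive, the other case being symmetric. Then $\omega>0$ on $\partial A$, and we may use $\theta=\mathbf 1_A\min\{\omega,0\}$ in \eqref{weak2}. We find $\|\nabla\theta\|_2\le1/(\eta J)$, so that, by the Poincar\'e inequality and \eqref{close},
\begin{equation}\label{sign}
\int_A\Delta\psi\ge-\frac C{\eta J}\ge-\delta .
\end{equation}

In case (i) we have $A=D_{S'}\setminus\overline{D_S}$ and $\mathcal F=\mathcal F_S$. The left-hand side of \eqref{sign} equals $\gamma_S-\gamma_{S'}$, which proves the first assertion. If we had $\mathcal F_S\le0$ and $\omega_{S'}>\omega_S+3\delta$, then the choice $s_1=\omega_S+\delta$, $s_2=\omega_{S'}-\delta$ would violate \eqref{claim}.

In case (ii), suppose that $S'\subset D_S$. The side of $S'$ that contains $\R^2\setminus D_S$ contains every $K_j$ with $j\notin I(S)$, so it is $D_{S'}$. Hence $A=D_S\cap D_{S'}$, and the left-hand side of \eqref{sign} equals $-\gamma_S-\gamma_{S'}\le-2\delta$. This is a contradiction.
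\end{proof}

The next estimate is a localized energy inequality.

\begin{proposition}\label{energy}
Let $D$ be either $\R^2$ or a domain bounded by active streamlines $S_1,\dots,S_m$ such that $D\subset D_{S_i}$ for all $i$. Let $V_D$ be the $V$-measure of the active streamlines contained in $D$. Then
$$
\eta\int_D|\Delta\psi|^2+\eta\sum_{i=1}^m|\omega_{S_i}|\,\gamma_{S_i}\le C\,(V_D+\delta^{1/4}).
$$
\end{proposition}
\begin{proof}
Notice that $m\le N+1$. Let $\theta$ be the continuous function that equals $\psi$ in $D$ and is locally constant outside $D$. Take $\xi\in C_c^\infty(\Omega)$ equal to $1$ near $\partial D$. We use \eqref{weak} for $(1-\xi)\theta$ and \eqref{weak2} for $\xi\theta$, and in the latter we integrate by parts on both sides of $\partial D$. Since $v\cdot\nabla\psi=0$, the sum of the two identities reads
$$
\eta\int_{D\cap\Omega}\omega\Delta\psi-\eta\sum_{i=1}^m\int_{S_i}\omega\,(n_{S_i}\cdot\nabla\psi)=-\int_{D\cap\Omega}\omega\,b\cdot\nabla\psi+J^{-1}\int_{D\cap\Omega}f\cdot v .
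$$
By \eqref{close} and the choice of $n_{S_i}$, the left-hand side differs from that of the statement by at most $C\delta$. The last term is also bounded by $C\delta$.

In the remaining integral, the levels in $E$ contribute at most $C\delta^{1/4}$, by \eqref{bad}. On the good levels we apply the coarea formula, noticing that a streamline is either contained in $D$ or disjoint from it. Replacing $\omega$ by $\omega_S$ on each $S$ costs at most $\delta\int_\Omega|b||\nabla\psi|\le C\delta$. What is left is bounded by
$$
\int_{\{S\subset D\}}|\omega_S|\left|\int_Sb\cdot n\right|d\mu .
$$
The inner integral vanishes if $S$ is not essential, and it is bounded by $\sum_j|\mathcal F_j|\le C$ otherwise. The whole expression is thus at most $C(V_D+\delta)$.
\end{proof}

\subsection{Boundary data with arbitrary fluxes}

We can now prove the main result of the article.

\begin{theorem}\label{main}
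Let $\Omega\subset\R^2$ be a bounded Lipschitz domain. There exist $C,\kappa>0$, depending only on $\Omega$, with the following property. For any $\eta>0$, any $f\in H^1(\Omega)$ and any $h\in H^{1/2}(\partial\Omega)$ satisfying \eqref{flux}, every weak solution of \eqref{ns} obeys
$$
\|\nabla u\|_{L^2(\Omega)}\le C\,U\Rey^\kappa,\qquad\text{where}\quad U=\eta+\|h\|_{H^{1/2}(\partial\Omega)}+\|f\|_{H^1(\Omega)}^{1/2},\quad\Rey=\frac U\eta .
$$
\end{theorem}
\begin{proof}
We take $U=1$, so that \eqref{norm} holds. With $\alpha$ as in Proposition \ref{ucp}, we define
$$
P=2^{N+1},\qquad\beta=1+\frac{14}\alpha,\qquad\sigma_k=(\varepsilon\eta)^{\beta^k}\quad(0\le k\le P),\qquad\delta=\sigma_P^4 .
$$
Here $\varepsilon\in(0,1)$ will be taken small, depending only on $\Omega$, and the constants $C$, $c$ in the four steps below do not depend on it. We show that \eqref{H} is impossible. This gives $J\le C_0(\eta\delta)^{-3a-6}$, which is a power of $1/\eta$, and proves the theorem. So let us assume \eqref{H}.

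\smallskip
\emph{Step 1: a gap between the types.} Let $\mathcal G_I$ be the family of active streamlines of type $I$. Proposition \ref{energy} with $D=\R^2$ gives $\eta\le C\sum_IV(\mathcal G_I)+C\varepsilon\eta$. Hence $V(\mathcal G_I)\ge\sigma_0$ for some $I$, if $\varepsilon$ is small. There are fewer than $P$ types, so one of the $P$ intervals $(\sigma_{k+1},\sigma_k)$ contains none of the numbers $V(\mathcal G_I)$. For this $k$ we put
$$
\sigma=\sigma_k\le\varepsilon\eta,\qquad\tau=\sigma^\beta\ge\delta^{1/4}.
$$
Every type is either \emph{small}, meaning that $V(\mathcal G_I)\le\tau$, or \emph{large}, meaning that $V(\mathcal G_I)\ge\sigma$. At least one type is large.

\smallskip
\emph{Step 2: one streamline for each large type.} Let $I$ be large. The order on $\mathcal G_I$ is induced by the injective function $S\mapsto|D_S\cap\Omega|$, and $V$ has no atoms. Hence $\mathcal G_I$ has an initial segment $\mathcal A_I$ with $V(\mathcal A_I)=\tau$. Each $S\in\mathcal A_I$ precedes all members of $\mathcal G_I\setminus\mathcal A_I$, a family of $V$-measure at least $\sigma/2$. We apply \eqref{V} to this family. In view of Proposition \ref{order}(i) and of $\delta\le\sigma^\beta$, every $S\in\mathcal A_I$ satisfies
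\begin{equation}\label{lower}
\gamma_S\ge c\sigma,\qquad\text{and}\qquad|\omega_S|\ge c\sigma\ \ \text{ if }\ \mathcal F_S\le0 .
\end{equation}
We now choose $S_I\in\mathcal A_I$ such that
\begin{equation}\label{alt}
\text{either}\quad\varrho(\psi|_{S_I})\ge\sigma^6\qquad\text{or}\qquad|\omega_{S_I}|\ge c\,\tau\sigma^{-3}.
\end{equation}
This is possible: if no member of $\mathcal A_I$ has the first property, then $\mu(\mathcal A_I)\le C\sigma^3$ by \eqref{V}, whereas $V(\mathcal A_I)=\tau$.

\smallskip
\emph{Step 3: a region with small energy.} The curves $S_I$ are disjoint. If there are $m$ of them, their complement has $m+1$ components, and each normal $n_{S_I}$ points into exactly one component. Hence there is a component $D$ such that $D\subset D_S$ for every curve $S$ of its nonempty boundary. We claim that $V_D\le P\tau$.

A small type contributes at most $\tau$ to $V_D$. If $I$ is large and $S_I\subset\partial D$, the streamlines of type $I$ contained in $D$ precede $S_I$, so they also contribute at most $\tau$. Finally, let $I$ be large with $S_I\not\subset\partial D$, and suppose that some $S\in\mathcal G_I$ lies in $D$. Then a curve $S_{I'}\subset\partial D$, with $I'\ne I$, separates $S$ from $S_I$. The annular region between $S$ and $S_I$ contains no $K_j$, so $I'$ must be the complement of $I$. But $S\subset D\subset D_{S_{I'}}$, which contradicts Proposition \ref{order}(ii). The claim is proved.

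Since $\eta\ge\sigma$ and $\delta^{1/4}\le\tau$, Proposition \ref{energy} and the first bound in \eqref{lower} give
\begin{equation}\label{small}
\int_D|\Delta\psi|^2\le C\,\tau\sigma^{-1},\qquad|\omega_S|\le C\,\tau\sigma^{-2}\quad\text{ for every curve }S\subset\partial D .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Recall that $\sigma\le\varepsilon$ and $\beta\ge15$. For $\varepsilon$ small, the second bound in \eqref{small} excludes the second alternative in \eqref{alt}, and it also excludes $|\omega_S|\ge c\sigma$. By \eqref{lower} and \eqref{alt}, every curve $S\subset\partial D$ therefore satisfies
$$
\mathcal F_S>0\qquad\text{and}\qquad\varrho(\psi|_S)\ge\sigma^6 .
$$
The total flux out of $D$ is positive and $u$ is solenoidal in $\Omega$, so $D$ contains some $K_j$. Proposition \ref{ucp} and \eqref{small} now give
$$
\sigma^6\le C\,(\tau\sigma^{-1})^{\alpha/2}=C\sigma^7 ,
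$$
which is false for $\varepsilon$ small. Hence \eqref{H} cannot hold.
\end{proof}

\begin{remark}
Some positive power of $\Rey$ is needed in Theorem \ref{main}. In the annulus $1<r<2$, the classical spiral flow
$$
u=\frac1r\,e_r+\frac{r^k-1}{(2^k-1)\,r}\,e_\vartheta,\qquad k=2+\frac1\eta,
$$
solves \eqref{ns} with $f=0$ and boundary values independent of $\eta$. It satisfies $\|\nabla u\|_2\ge c\,\eta^{-1/2}$, so $\kappa\ge1/2$ for this domain. The exponent produced by our proof is far larger.
\end{remark}

\begin{remark}
The bound in Theorem \ref{main} is uniform over the data $(\lambda h,\lambda f)$, $\lambda\in[0,1]$. By the Leray-Schauder degree it therefore implies that \eqref{ns}--\eqref{flux} is solvable. Existence is due to \cite{kpr}, see also \cite{zhang}; what is new here is the rate.
\end{remark}

\section{On the drag and lift at large Reynolds numbers}\label{forces}

Let $d\in\{2,3\}$, and let $B_r\subset\R^d$ be the ball of radius $r$ centered at the origin. The obstacle $K\subset B_1$ is the closure of a Lipschitz domain, the container $Q\supset B_3$ is a bounded Lipschitz domain, and $\Omega=Q\setminus K$ is assumed to be connected. We consider weak solutions of \eqref{ns} with
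\begin{equation}\label{past}
f=0,\qquad u=0\ \text{ on }\partial K,\qquad u=Ue_1\ \text{ on }\partial Q ,
\end{equation}
extended by $0$ in $K$ and by $Ue_1$ outside $Q$.

\begin{definition}
The \textbf{force} $F_K\in\R^d$ exerted on the obstacle is determined by
\begin{equation}\label{force}
F_K\cdot e=-\int_\Omega\big[\eta\,\nabla u\cdot\nabla q+(u\cdot\nabla)u\cdot q\big]\qquad\forall e\in\R^d ,
\end{equation}
where $q\in H^1(\R^d)$ is any solenoidal field equal to $e$ in $K$ and to $0$ outside $Q$.
\end{definition}

The right-hand side does not depend on $q$, by the weak formulation. Identity \eqref{force} is the volume integral formula for the surface force in \cite[Proposition 4.1]{sperone}; the term $\int(\nabla u)^\intercal\cdot\nabla q$ appearing there vanishes for such fields. The choice $q=e_1-u/U$ gives the energy identity
\begin{equation}\label{power}
U\,F_K\cdot e_1=\eta\|\nabla u\|_2^2 .
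\end{equation}

\begin{theorem}\label{drag}
Let $u$ be a weak solution of \eqref{ns} with the data \eqref{past}, and let $\Rey=U/\eta\ge1$. The following bounds hold with a constant $C$ that depends only on $K$.
\begin{itemize}
\item[(i)] If $d=2$, then $\|\nabla u\|_2\le CU\Rey^3$ and $|F_K|\le CU^2\Rey^5$.
\item[(ii)] If $d=3$ and $K$, $Q$, $u$ are symmetric under rotations about the $x_1$-axis, then $\|\nabla u\|_2\le CU\Rey^{15/4}$ and $|F_K|\le CU^2\Rey^{13/2}$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $U=1$, $W=\|\nabla u\|_2$ and $X=1+\|u\|_{H^1(B_3)}$. Since $u=0$ in $K$, we have $X\le C(1+W)$. Fix $\xi\in C_c^\infty(B_2;[0,1])$ equal to $1$ in $B_1$. For $\Lambda\ge1$, take $g$ as in \eqref{g}, with the single value $c_0=0$ and $t=\Lambda X^{1/3}$.

(i) Write $u=\nabla^\perp\phi$ with $\phi=0$ on $K$. Given a unit vector $e$, let $\Psi$ be the product of $\xi$ and the linear function whose skew gradient is $e$. With $\Theta=\Psi g(\phi)$, the field $q=\nabla^\perp\Theta$ is admissible in \eqref{force}. By Proposition \ref{ext},
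\begin{equation}\label{f2}
|F_K\cdot e|=\left|\int_{\R^2}(\curl u)(\eta\Delta\Theta+u\cdot\nabla\Theta)\right|\le CW\left(\eta+\frac{\eta X}\Lambda+\Lambda^{1/2}X^{2/3}\right).
\end{equation}
We take $e=e_1$, use \eqref{power} and fix $\Lambda$ large. As in Theorem \ref{zero}, we get $W\le C\eta^{-3}$. Then \eqref{f2} gives $|F_K|\le C\eta^{-5}$.

(ii) Put $\zeta=e_1\times x$ and $r=|\zeta|$. The flow has no swirl. Indeed, if $\Gamma=u\cdot\zeta$, then $\Gamma\zeta$ is a solenoidal field in $H^1_0(\Omega)$, and testing with it gives $\eta\int|\nabla\Gamma|^2=0$. By symmetry and incompressibility, $\zeta\times u$ is curl-free. Hence there is $\phi\in H^2_{\rm loc}(\R^3)$, vanishing on $K$, such that
$$
\nabla\phi=\zeta\times u,\qquad|\nabla\phi|=r|u|,\qquad\nabla\phi\times\zeta=r^2u .
$$
The field $q_0=\frac12\nabla\times(\xi\zeta)$ is the type of extension used in \cite[Proposition 4.2]{sperone}. We replace it by
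$$
q=\tfrac12\nabla\times\big(\xi\,g(\phi)\,\zeta\big)=g(\phi)\,q_0+\tfrac12\,\xi\,r^2g'(\phi)\,u ,
$$
which is admissible in \eqref{force} for $e=e_1$. Let $E=\operatorname{supp}g$. Proposition \ref{thin} with $Z=\xi^2|u|^2\nabla\phi$ gives $\int_{\{\phi\in E\}}\xi^2|u|^2|\nabla\phi|^2\le CtX^3$. Therefore
\begin{equation}\label{q3}
\|\nabla q\|_2\le C\big(1+X/t+X^{3/2}t^{-3/2}\big)\le C(1+X/\Lambda).
\end{equation}
The second summand of $q$ is parallel to $u$, so that
\begin{equation}\label{c3}
\left|\int_\Omega(u\cdot\nabla)u\cdot q\right|=\left|\int_{\R^3}g(\phi)\,\big((\nabla\times u)\times u\big)\cdot q_0\right|\le CW\,\|u\|_{L^2(B_2\cap\{\phi\in E\})}.
\end{equation}

To bound the last norm, we take $\rho\in(0,1]$ and write $|u|^2=(|\nabla\phi|^2+\rho^2|u|^2)/(r^2+\rho^2)$. We apply Proposition \ref{thin} with $Z=\tilde\xi\,\nabla\phi/(r^2+\rho^2)$, where $\tilde\xi\in C_c^\infty(B_3;[0,1])$ equals $1$ in $B_2$. Here $|\nabla\cdot Z|\le C(|u|+r|\nabla u|)/(r^2+\rho^2)$. Moreover $\|u\|_{L^6(B_3)}\le CX$ and, on $B_3$,
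$$
\Big\|\frac1{r^2+\rho^2}\Big\|_{6/5}+\Big\|\frac r{r^2+\rho^2}\Big\|_2\le C\rho^{-1/3},\qquad\Big\|\frac{\rho^2}{r^2+\rho^2}\Big\|_{3/2}\le C\rho^{4/3}.
$$
With $\rho=X^{-2/5}$ we obtain
$$
\int_{B_2\cap\{\phi\in E\}}|u|^2\le C\big(tX\rho^{-1/3}+X^2\rho^{4/3}\big)\le C\Lambda X^{22/15}.
$$
Inserting this bound, \eqref{q3} and \eqref{c3} into \eqref{force} and \eqref{power}, we find
$$
\eta W\le C\big(\eta+\eta X/\Lambda+\Lambda^{1/2}X^{11/15}\big).
$$
For $\Lambda$ large this gives $W\le C\eta^{-15/4}$. Finally, $F_K$ is parallel to $e_1$ by symmetry, so $|F_K|=\eta W^2\le C\eta^{-13/2}$.
\end{proof}

\begin{remark}
The constants in Theorem \ref{drag} do not depend on $Q$. By weak lower semicontinuity and \eqref{force}, the bounds pass to the exterior flows obtained by Leray's method of invading domains \cite{leray}. Whether the drag coefficient $|F_K|/U^2$ of all steady flows stays bounded as $\Rey\to\infty$ is not decided by our results.
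\end{remark}

\end{document}
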